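\documentclass{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\W{\mathbb W}
\def\CC{\mathcal C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Periodic free fall without collisions in the 3 body problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Three point masses released from rest move periodically if they ever come to rest again. Thousands of such motions have been found numerically, but those proved to exist contain binary collisions. We prove that for almost every choice of nearly equal masses there are infinitely many without collisions, and that the reduced sequence of syzygies between the two rests can be prescribed at will. The proof uses the classical oscillation near Euler's triple collision, described by Montgomery's signed distance $S$ to the collinear configurations. The depth of a close triple encounter controls the phase of $S$, and we tune this phase so that the bodies stop. A non-resonance argument at the Lagrange restpoint removes the binary collisions. For the same masses we obtain a zero angular momentum periodic solution in every reduced free homotopy class.
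\end{abstract}

\maketitle

\section{Results.}

Release three point masses from rest and let them fall under Newton's law of attraction. The resulting solution is called a {\it brake orbit}. It is planar, with zero angular momentum and negative energy. If the three bodies are all at rest at some later instant, they retrace their paths, and the solution is periodic. Can this happen without two of them colliding on the way?

We set $G=1$ and normalize the masses by $m_1+m_2+m_3=3$.

\begin{theorem}\label{thmA}
For Lebesgue almost every mass triple in a neighborhood of $(1,1,1)$, the three-body problem has, at each negative energy, infinitely many non-congruent collision-free periodic brake orbits.
\end{theorem}

Theorem \ref{thmA} follows from a more precise statement. A {\it syzygy} is a collinear instant. Give it the letter $\ell_k$ if body $k$ is in the middle. The {\it word} of a collision-free arc is the product of its letters, in temporal order, in the group
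$$\W=\langle \ell_1,\ell_2,\ell_3 \mid \ell_1^2=\ell_2^2=\ell_3^2=1\rangle .$$

\begin{theorem}\label{thmB}
For the same masses, every element of $\W$ other than $1$ is the word of a collision-free solution between two consecutive instants of rest.
\end{theorem}

The construction can also be closed up into a loop. A {\it reduced free homotopy class} is a free homotopy class of loops of collision-free configurations modulo rotation.

\begin{theorem}\label{thmC}
For the same masses, every reduced free homotopy class contains a collision-free solution which has zero angular momentum and is periodic modulo rotation.
\end{theorem}

{\sc Earlier work.} The search for periodic free fall began with a conjecture of Meissel in 1893, reported by Burrau \cite{Burrau}. Standish \cite{Standish} found a collision-free example numerically. Li and Liao \cite{LiLiao} found hundreds, and predicted that there are infinitely many and that they occur for all mass ratios. Thousands more appear in \cite{Hristov}. Existence proofs were given by Moeckel, Montgomery and Venturelli \cite{MMV} and by N.-C. Chen \cite{Chen}. Their orbits are isosceles and pass through regularized binary collisions. See \cite{Dropping, Halfway} for accounts of the subject. We know of no earlier proof that even one collision-free periodic brake orbit exists.

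Theorem \ref{thmC} concerns a question of Hsiang (see \cite{Blowup}). Moeckel and Montgomery \cite{MM} realized every class for equal and nearly equal masses with small {\it nonzero} angular momentum, and left the value zero open.

{\sc What is not proved.} The neighborhood is not explicit. The excluded null set contains the point $(1,1,1)$, so exactly equal masses are not covered.

\medskip

We describe nearly collinear motion as follows. Let $\Sigma$ be the set of collinear configurations. Let $S$ be the distance to $\Sigma$ in the mass metric, with the sign of the oriented area of the triangle.

\begin{proposition}[Montgomery \cite{Osc}, Proposition 1.1]\label{osc}
Along a zero angular momentum solution, wherever $S$ is smooth,
\begin{equation}\label{S}
\ddot S=-gS,\qquad g=g(q,\dot q)>0 .
\end{equation}
\end{proposition}

In \cite{Osc} this equation and Sturm comparison force $S$ to vanish again and again. We use the phase of the classical oscillation near Euler's triple collision as a shooting parameter.

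\section{Motivation and main ideas.}

A solution close to $\Sigma$ is a collinear solution together with a small solution of (\ref{S}). It comes to rest if the collinear part stops at an instant when $\dot S=0$. Euler's homothetic solution leaves triple collision, stops, and falls back. For unit masses with spacing $d$ it satisfies $\ddot d=-5/(4d^2)$, and along it $g=3/d^3$. At time $t$ after the collision we therefore have $g\sim 8/(15t^2)$. Since $8/15>1/4$, Sturm comparison shows that $S$ oscillates infinitely often as $t\to 0$. So a solution which emerges from a close triple encounter near Euler's shape reaches its largest size with a phase that turns round and round as the encounter is made deeper. Suitable depths give $\dot S=0$.

{\sc Heuristics.} Our solutions alternate between {\it passages} near triple collision and {\it excursions} near $\Sigma$. Each excursion can be tuned to write a letter of our choice. A passage writes a word $b$ about which we know nothing. But we can run passages backwards as well as forwards, so $b$ only conjugates the word written by the excursions.

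{\sc The difficulty.} A deep encounter usually ejects one body for good. We need encounters which begin and end near Euler shapes, and which are free of binary collisions. The encounters used in \cite{MM} need angular momentum, which a brake orbit does not have. Ours come from an indirect argument which says nothing about their collisions. These have to be removed afterwards.

{\sc Ingredients.} The proof rests on four facts.
\begin{itemize}
\item Fact 1. As the depth varies, the amplitude of $S$ traces a logarithmic spiral, and a spiral crosses its mirror image (Proposition \ref{excursion}).
\item Fact 2. An encounter which begins near an equilateral shape can eject any one of the three bodies (Lemma \ref{three}).
\item Fact 3. For almost all masses, one of the borderline encounters ends near an Euler shape (Proposition \ref{bridge}(a)).
\item Fact 4. The colliding orbits near that encounter lie on analytic arcs. An analytic arc can leave a non-resonant saddle only along an axis (Lemma \ref{axis}).
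\end{itemize}

The spiralling at Euler's configuration is classical. Devaney \cite{Devaney}, Moeckel \cite{M81, M89}, and Sim\'o and Mart\'\i nez \cite{SM} used it to build chains of near collisions, and the intersection of opposite spirals is taken from \cite{M81, MM}. Our gluing is a version, by Brouwer degree, of the method of windows in \cite{M89}. Connections between restpoints in the planar problem were studied, in part numerically, by Sim\'o and Sus\'\i n \cite{SS}. We use none of their numerical results.

\section{Set-up and blow-up.}

By scaling we may fix the energy to be $-1$. The angular momentum is zero throughout, and the masses lie in a neighborhood of $(1,1,1)$ which we shrink finitely many times.

\subsection{The equations.}
Configurations modulo translation and rotation form a cone over the {\it shape sphere}, of radius $1/2$. Write $r$ for the size in the mass metric, $s$ for the shape, and $-U(s)/r$ for the potential. Collinear shapes form the equator. The three binary collision points cut it into arcs, and on arc $k$ body $k$ is in the middle. McGehee's variables \cite{McGehee} are $dt=r^{3/2}d\tau$, $v=r'/r$ and $w=s'$, where $'=d/d\tau$. They satisfy
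\begin{equation}\label{blow}
r'=vr,\quad v'=\tfrac12|w|^2-r,\quad \nabla_\tau w=\nabla U-\tfrac12 vw,\quad \tfrac12(v^2+|w|^2)=U-r .
\end{equation}
Time reversal is $R(r,s,v,w)=(r,s,-v,-w)$. Reflection in the equator is a symmetry, denoted $\rho$.

We regularize binary collisions in the manner of Levi-Civita. Near a binary point take a conformal coordinate $z$, real on the equator, set $z=\nu^2$, lift the momentum canonically, and multiply the vector field by $|\nu|^2$. This gives an analytic flow, depending analytically on the masses; see \cite{MMreg}. Over each binary point, for given $(r,v)$, there is a circle of collision states, one for each direction of approach.

The {\it collision manifold} $\CC=\{r=0\}$ is invariant and four-dimensional. On it $v$ is proper, and strictly increasing along non-constant orbits. Each central configuration gives a restpoint with $v=\sqrt{2U}$. These are the Lagrange restpoints $L=L_+$ and $L_-=\rho L$, and the Euler restpoints $E_1,E_2,E_3$. Their images under $R$ carry a star, and there are no other restpoints. Put $v_L=v(L)$. Since the equilateral shapes minimize $U$, no restpoint has $|v|<v_L$.

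\subsection{Linearization.}
Near an unstarred restpoint we divide the vector field by $v$, so that time becomes $\log r$. The exponents are $1$, in the direction of $r$, and the roots of $2\mu^2+\mu=h$, where $h$ runs over the eigenvalues of $\operatorname{Hess}U/U$. We use two theorems on a smooth vector field at a hyperbolic zero with eigenvalues $\lambda_i$.
\begin{itemize}
\item (Belitskii \cite{Bel}.) It is $C^1$-linearizable if $\operatorname{Re}\lambda_i\ne\operatorname{Re}\lambda_j+\operatorname{Re}\lambda_l$ whenever $\operatorname{Re}\lambda_j<0<\operatorname{Re}\lambda_l$.
\item (Sternberg \cite{Stern}.) It is $C^\infty$-linearizable if no $\lambda_i$ equals $\sum n_j\lambda_j$ with integers $n_j\ge0$ and $\sum n_j\ge2$.
\end{itemize}

{\sc At Euler.} For equal masses $h=29/5$ along the equator and $h=-7/5$ across it. So for our masses the exponents at $E_k$ are
$$1,\quad a,\quad -a-\tfrac12,\quad -\lambda,\quad -\bar\lambda,\qquad \lambda=\tfrac14+i\omega,$$
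with $a\approx1.47$ and $\omega\approx0.80$, both depending on $k$. The complex pair describes the oscillation of $S/r$. Belitskii's condition holds. We get $C^1$ coordinates $(r,\hat\xi,\hat\eta,\hat\zeta)\in\R^3\times\C$, on a product of intervals and a disc, in which the flow is linear with rates $1,a,-a-\frac12,-\lambda$. Here $r$ is the size itself, which already has rate $1$. Averaging the conjugacy over $\{1,\rho\}$, we arrange that $\rho$ only changes the sign of $\hat\zeta$. Then $\{\hat\zeta=0\}$ is the collinear problem. For $r>0$ the functions
$$\xi=\hat\xi r^{-a},\qquad \eta=\hat\eta r^{a+1/2},\qquad \zeta=\hat\zeta r^{\lambda}$$
are constant along orbits in the chart. We call $\zeta$ the {\it amplitude} of $S$.

{\sc At Lagrange.} Here $h=\frac32(1\pm\kappa)$, where $\kappa^2=\frac1{18}\sum_{i<j}(m_i-m_j)^2$; see \cite{Siegel}. Within $\CC$ the exponents are $\mu_i$ and $-\mu_i-\frac12$, with
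$$\mu_1=\tfrac14\big(\sqrt{13-12\kappa}-1\big),\qquad \mu_2=\tfrac14\big(\sqrt{13+12\kappa}-1\big).$$
For all but countably many $\kappa$,
\begin{equation}\label{G1}
1,\ \mu_1,\ \mu_2\ \text{ are linearly independent over }\mathbb Q .
\end{equation}
In that case Sternberg's condition holds. We get smooth coordinates $(u,y)\in\R^2\times\R^2$ on $\CC$ near $L$, in which $u_i$ has rate $\mu_i$ and $y_i$ has rate $-\mu_i-\frac12$. Scale them so that $\{|u|,|y|\le1\}$ lies inside the chart. An orbit in this set with $u\neq0$ leaves it at some $u=e^{i\varphi}$. We call $\varphi$ its {\it exit angle}. The {\it axes} are the orbits lying on the coordinate axes.

\subsection{Walls and the bridge.}
In this subsection and in Section \ref{secBridge}, stable and unstable manifolds are taken within $\CC$.

An orbit in $\CC$ either converges to a restpoint or has $v\to\infty$. In the second case its shape tends to one binary point, because $2U\ge v^2$. We say that it {\it escapes}. The escaping orbits form three disjoint {\it basins}. They are open, also when the masses are allowed to vary.

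\begin{lemma}\label{walls}
The set $\CC'=\{v>-v_L\}\setminus (W^s(L_+)\cup W^s(L_-))$ is open. In it each $W^s(E_k)$ is a closed analytic hypersurface, depending analytically on the masses, whose two local sides lie in two different basins. All other points of $\CC'$ escape.
\end{lemma}

{\sc Proof.} The two unstable branches of $E_k$ are collinear. They have $v>v(E_k)$, so they cannot return to Euler's shape. Hence they escape at the two ends of arc $k$. An orbit near $E_k$ which is off the local stable manifold follows one of these branches into its basin. Now pull this picture back by the flow. QED

\medskip

We call the $W^s(E_k)$ {\it walls}. Similarly, an orbit near $L_\pm$ which is off the local stable manifold reaches $v>v_L$. So the $W^s(L_\pm)$ are closed analytic surfaces in $\{v>-v_L\}$.

The non-constant orbits of $W^u(L)$ form an analytic circle, and so do those of $W^u(L^*)$. Such a circle {\it crosses} a wall at an orbit if the intersection is isolated and the circle changes sides there.

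\begin{proposition}[The bridge]\label{bridge}
For almost all masses near $(1,1,1)$, condition (\ref{G1}) and the following hold.
\begin{itemize}
\item[(a)] $W^u(L^*)$ crosses some wall $W^s(E_k)$ at an orbit $\beta$.
\item[(b)] $W^u(L)$ crosses $W^s(E_3)$ at a collision-free orbit $\gamma$ which is not an axis.
\item[(c)] Let $x_n$ be points of $\{0<|u|\le1,\ |y|\le1\}$ converging to a point of $R\beta$. Suppose that the forward orbit of each $Rx_n$ converges to $E_k$ and has a binary collision. Then the exit angles of the $x_n$ accumulate only at multiples of $\pi/2$.
\end{itemize}
\end{proposition}

These are the masses of our theorems. We prove the proposition in Section \ref{secBridge}. The orbit $\beta$ itself may have collisions.

\section{Excursions: tuning the oscillator.}

Fix an Euler restpoint $E_k$. We use the following observation twice.

\begin{lemma}\label{mirror}
Let $N(x_1,x_2)=(x_1,-x_2)$ act on an invariant open subset of the plane. Let $\Gamma$ be a connected, properly embedded analytic curve in that set, with $N\Gamma\ne\Gamma$. If $x_2$ changes sign along $\Gamma$ at $p$, then $p$ is an isolated point of $\Gamma\cap N\Gamma$, with intersection number $\pm1$.
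\end{lemma}

{\sc Proof.} The point is isolated by analytic continuation. If $\Gamma$ is locally a graph $x_1=f(x_2)$, then $f(x_2)-f(-x_2)$ is odd with an isolated zero, so it changes sign. Otherwise the two curves are graphs $x_2=\pm f(x_1)$, and $f$ changes sign. QED

\subsection{The collinear part.}
The solutions ejected from $E_k$ are those with $\eta=\zeta=0$. They are collinear and are parameterized by $\xi\in\R$. The value $\xi=0$ gives the homothetic solution. Let $\theta$ be arclength on arc $k$, measured from Euler's shape and oriented like $\xi$. The function $U(\theta)$ has $U_{\theta\theta}>0$, and (\ref{blow}) gives
\begin{equation}\label{convex}
(r^{1/2}\theta')'=r^{1/2}U_\theta .
\end{equation}
So for $\xi>0$ both $\theta$ and $\theta'$ stay positive until the first collision.

A collision does occur. At energy $-1$ the smallest mutual distance is bounded above, so the acceleration of the largest mutual distance is less than a negative constant. The collision is not triple, since that would require $\theta\to0$. The values of $(r,v)$ at this binary collision trace an analytic curve $\Gamma$ in $\{r>0\}$ as $\xi$ runs over $(0,\infty)$.

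As $\xi\to\infty$ the solution follows an unstable branch of $E_k$ in $\CC$. So $\Gamma$ tends to a point $(0,v_\infty)$ with $v_\infty>v_E:=v(E_k)$. As $\xi\to0$ it follows the homothetic solution and then a collinear unstable branch of $E_k^*$. So $\Gamma$ tends to a point $(0,v_0)$ with $v_0>-v_E$.

We claim that $v_0<0$. By continuity it is enough to take equal masses. Then $v_E^2=5\sqrt2$, and at distance $\phi\le\pi/6$ from the binary point,
$$2U=\sqrt2\big(\csc\phi+\csc(\tfrac\pi3-\phi)+\csc(\tfrac\pi3+\phi)\big)\le\sqrt2\Big(\frac{\pi}{3\phi}+3\Big)\le v_E^2\,\frac{\pi}{6\phi}.$$
On $\CC$ we have $dv\le\frac12\sqrt{2U}\,|d\phi|$. Hence $v_0\le-v_E+\pi v_E/6<0$.

Thus $\Gamma$ is properly embedded, and $v$ changes sign along it. It differs from its image under $(r,v)\mapsto(r,-v)$, because $v_\infty>|v_0|$. Choose a point where $v$ changes sign. The collision state there is fixed by $R$, so the solution bounces once and retraces its path to triple collision. The same reasoning applies for $\xi<0$.

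\begin{definition}
There are four {\it types} of excursion at $E_k$, labelled by $c\in\{0,1,2,3\}$. For $c=0$ and $c=k$ put $\xi_c=0$. For the other two values, the {\it bounce types}, let $\xi_c$ be the parameter of the chosen solution in which body $k$ bounces off body $c$. Put $\epsilon_0=1$ and $\rho_0=\mathrm{id}$. For $c\ne0$ put $\epsilon_c=-1$ and $\rho_c=\rho$.
\end{definition}

Choose $r_0$ so small that the points $(\xi_c,0,0)$ of the section $\Pi=\{r=r_0\}$ lie inside the chart. Starting near such a point, follow the flow until $r$ comes down through $r_0$ near $E_k^*$, and then apply $R$. This defines an involution $\Phi$ of a neighborhood of $(\xi_c,0,0)$ in $\Pi$. It commutes with $\rho$. So as $(\eta,\zeta)\to0$, uniformly for $\xi$ near $\xi_c$,
\begin{equation}\label{Phi}
\Phi(\xi,\eta,\zeta)=\big(\psi(\xi)+o(1),\ M(\xi)\zeta+o(|\zeta|)\big).
\end{equation}
Here $\psi(\xi)\in\R^2$, and $M(\xi)$ is the real-linear map of $\C$ obtained by solving (\ref{S}) along the collinear solution.

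Near the homothetic solution $v$ has a simple zero, where the size is largest. Let $(w_\parallel,w_\perp)$ be the components of $w$ at that instant, along and across the equator. They are functions on $\Pi$, and by symmetry $w_\perp=\Lambda(\xi)\zeta+o(|\zeta|)$ with $\Lambda(\xi)$ real-linear. The bodies stop if $w_\parallel=w_\perp=0$.

\subsection{The phase.}

\begin{proposition}\label{excursion}
Let $A\in\C\setminus\{0\}$. For each type $c$ there is $\sigma_c\in\R$ such that the following hold.
\begin{itemize}
\item[(i)] The map
$$F_c(\xi,\sigma,\tilde\xi,\tilde\sigma)=\big(\psi(\xi)-(\tilde\xi,0),\ \epsilon_cM(\xi)(Ae^{\lambda\sigma})-Ae^{\lambda\tilde\sigma}\big)$$
has an isolated zero of degree $\pm1$ at $(\xi_c,\sigma_c,\xi_c,\sigma_c)$.
\item[(ii)] The map $F_{\rm stop}(\xi,\sigma)=\big(w_\parallel(\xi,0,0),\ \Lambda(\xi)(Ae^{\lambda\sigma})\big)$ has an isolated zero of degree $\pm1$ at $(0,\sigma_0)$.
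\item[(iii)] Consider solutions through points $(\xi,\eta,\zeta)\in\Pi$ close to $(\xi_c,0,0)$, with $\zeta\ne0$ and $\arg\zeta$ close to $\arg(Ae^{\lambda\sigma_c})$. They have no collision during the excursion. For a bounce type they cross arc $c$ exactly once, all in the same direction. All their other syzygies have the letter $\ell_k$. For $c=0$ they all have the same nonzero sign of $S$ when $v=0$.
\end{itemize}
\end{proposition}

{\sc Proof.} The collinear solution $\xi_c$ is symmetric about its middle instant. Along it, the linear equation (\ref{S}) has a line of even solutions and a line of odd ones. These are the eigenlines of $M(\xi_c)$, with eigenvalues $1$ and $-1$.

At a bounce we read this in the regularizing coordinate, with $z>0$ on arc $k$. There $S$ is a nonzero multiple of $\operatorname{Re}\nu\operatorname{Im}\nu$. On the collinear solution $\operatorname{Re}\nu$ is odd, with a simple zero. The variation of $\operatorname{Im}\nu$ solves a regular second order linear equation. So a nonzero odd $S$ has $\operatorname{Im}\nu$ even, and therefore nonzero at the bounce.

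Thus $N=\epsilon_cM(\xi_c)$ is a linear reflection. The spiral $\sigma\mapsto Ae^{\lambda\sigma}$ crosses the fixed line of $N$ transversally. Let $\sigma_c$ be such a crossing. The spiral and its image under $N$ wind in opposite senses, so they are distinct. By Lemma \ref{mirror}, applied in $\C\setminus\{0\}$, the second component of $F_c$ with $\xi=\xi_c$ has an isolated zero of degree $\pm1$ in $(\sigma,\tilde\sigma)$.

The first component of $F_c$ involves only $(\xi,\tilde\xi)$. Its zeros are the intersections of the curve of ejection orbits with the curve of triple collision orbits. For a bounce type, transport both curves to the binary collision. They become $\Gamma$ and its mirror image, and Lemma \ref{mirror} applies. For $\xi_c=0$ the curves are transverse, because the linearization $(r^{1/2}\theta')'=r^{1/2}U_{\theta\theta}\theta$ of (\ref{convex}) has no nonzero solution decaying at both ends. As $F_c$ is triangular, its degree is the product of the two degrees. This proves (i).

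By (\ref{convex}), $w_\parallel(\xi,0,0)$ has the sign of $\xi$. The kernel of $\Lambda(0)$ is given by $\dot S=0$ at the middle instant. This is the even line, which the spiral crosses at $\sigma_0$. This proves (ii).

For (iii), away from the bounce the shape stays near the interior of arc $k$. Near the bounce, a collision or a crossing of arc $c$ requires $\operatorname{Re}\nu=0$, which happens once. The value of $\operatorname{Im}\nu$ at that instant is a $C^1$ function on $\Pi$, odd in $\zeta$. We saw that its derivative in the direction $Ae^{\lambda\sigma_c}$ is nonzero. So it has a fixed nonzero sign on our solutions. The last assertion follows in the same way, since a nonzero even solution of (\ref{S}) does not vanish at the middle instant of the homothetic solution. QED

\section{Proofs of the theorems.}

Fix masses as in Proposition \ref{bridge}. We mark objects at $E_k$ with a minus sign and objects at $E_3$ with a plus sign. It does not matter whether $k=3$.

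\subsection{Passages.}
For $T>0$, consider the orbit segment in $\CC$ near $L$ which starts with $y=e^{i\vartheta}$ and has $u=e^{i\varphi}$ after time $T$. Let $\vartheta_0$ be the angle of $R\beta\subset W^s(L)$, and $\varphi_0$ the angle of $\gamma\subset W^u(L)$. Take $(\vartheta,\varphi)$ near $(\vartheta_0,\varphi_0)$ and $T$ large.

Flow the final point of the segment along $\gamma$ for a fixed time, so that it lands in the chart at $E_3$. Apply $R$ to the initial point and flow it along $\beta$ for a fixed time, so that it lands in the chart at $E_k$. We choose the two times so that the landing shapes are not collinear. The orbit between the two landing points is a {\it passage}. It has a plus end and a minus end.

Let $f^\pm(\vartheta,\varphi,T)$ be the values of $\hat\xi$ at the landing points. As $T\to\infty$, $f^-$ converges uniformly to a function of $\vartheta$ alone, and $f^+$ to a function of $\varphi$ alone. By Proposition \ref{bridge}(a,b), these limits have isolated zeros at $\vartheta_0$ and $\varphi_0$, and change sign there.

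Now move the initial point off $\CC$. Keep its $s$ and $w$, and give it the size $r=e^{\tau^-}$. Put $\tau^+=\tau^-+T$. Let $\tau^-\to-\infty$ with $T$ bounded. The orbit converges to the passage in $\CC$, and $\log r$ changes along it by $\int v\,d\tau$. So at the landing points, uniformly,
\begin{equation}\label{land}
r=o(1),\quad \hat\xi=f^\pm+o(1),\quad \eta=o(1),\quad \zeta=e^{\lambda^\pm\tau^\pm}\big(A^\pm(\vartheta,\varphi,T)+o(1)\big),
\end{equation}
with continuous functions $A^\pm$. As $(\vartheta,\varphi,T)\to(\vartheta_0,\varphi_0,\infty)$ they tend to limits $A_0^\pm$. These are nonzero, because $\beta$ and $\gamma$ are not collinear.

\subsection{Choice of constants.}
The following choices do not depend on the word to be realized.

{\bf Step 1.} Apply Proposition \ref{excursion} at $E_k$ with $A=A_0^-$, for all four types. Apply it at $E_3$ with $A=A_0^+$, for type $0$ and for the stop. Enclose each of these six zeros in a small box containing no other zero. For small boxes and small $\delta>0$ the following remains true when each occurrence of $A$ is changed independently by at most $\delta$. Each map is bounded away from zero on the boundary of its box, and part (iii) applies throughout the box.

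{\bf Step 2.} Choose small closed intervals $I$ about $\vartheta_0$ and $J$ about $\varphi_0$, containing no other zeros of the limit functions. Since $\gamma$ is not an axis, we may take $J$ free of multiples of $\pi/2$. If $I,J$ are small enough and $T_0$ is large enough, then on $I\times J\times[T_0,\infty)$:
\begin{itemize}
\item $|A^\pm-A_0^\pm|<\delta/2$;
\item $f^-$ has fixed opposite signs at the two ends of $I$, and so has $f^+$ at the two ends of $J$;
\item every passage with $f^-=f^+=0$ is collision-free.
\end{itemize}
To see the last point, suppose there are colliding zeros with $T\to\infty$. Their initial points tend to a point of $R\beta$, since $f^-=0$ forces $\vartheta\to\vartheta_0$. Their collisions lie on the part which follows $\beta$, since $\gamma$ has none. Their exit angles lie in $J$. This contradicts Proposition \ref{bridge}(c).

{\bf Step 3.} We will set $\tau^\pm=\sigma^\pm-2\pi N^\pm/\omega^\pm$, with $\sigma^\pm$ taken from the boxes of Step 1 and $N^\pm$ integers. Then $e^{\lambda^\pm\tau^\pm}$ is $e^{\lambda^\pm\sigma^\pm}$ times the positive number $e^{-\pi N^\pm/(2\omega^\pm)}$. Fix $T_1$ so that for every $N^-$ there is an $N^+$ which puts $T=\tau^+-\tau^-$ in $[T_0,T_1]$ for all such $\sigma^\pm$. We always choose $N^+$ in this way.

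{\bf Step 4.} The zero set of $(f^-,f^+)$ in $I\times J\times[T_0,T_1]$ is compact. On each slice $T=\text{const}$ the degree is $\pm1$. The word of the passage, read from the minus end to the plus end, is locally constant near the zero set. By additivity of the degree, the zeros having some one word $b$ have nonzero degree on a slice. By homotopy invariance they have the same degree on every slice. Choose a relatively open neighborhood $\mathcal O$ of these zeros whose closure consists of collision-free passages with word $b$. Then $(f^-,f^+)$ is bounded away from zero on the relative boundary of $\mathcal O$.

\subsection{Gluing.}
Let $c_1,\dots,c_n$ be any finite sequence of types. Take $2n$ passages $P_1,\tilde P_1,\dots,P_n,\tilde P_n$. The unknowns are a pair $(\xi,\sigma)$ for each end of each passage, and a pair $(\vartheta,\varphi)$ for each passage. To each end attach the point $X=(\xi,\eta,\zeta)\in\Pi$. Here $\xi$ is the unknown, while $\eta$ and $\zeta$ are the values at the landing point. We impose the following equations.
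\begin{itemize}
\item[(1)] At each landing point, $\hat\xi-\xi r^a=0$. This says that the solution leaving that end runs inside the chart to $X$.
\item[(2)] The points $X,\tilde X$ at the minus ends of $P_i,\tilde P_i$ satisfy $\rho_{c_i}\Phi(X)=\tilde X$.
\item[(3)] For $i<n$, the points at the plus ends of $\tilde P_i,P_{i+1}$ satisfy $\Phi(X)=\tilde X$.
\item[(4)] The points at the plus ends of $P_1$ and $\tilde P_n$ satisfy $w_\parallel=w_\perp=0$.
\end{itemize}
The pairs $(\xi,\sigma)$ in each of (2), (3), (4) range over the corresponding box of Step 1, and each $(\vartheta,\varphi,T)$ ranges over $\mathcal O$. There are $12n$ real equations in $12n$ real unknowns.

Divide the $\zeta$-components of (2) and (3), and $w_\perp$ in (4), by the positive numbers of Step 3. Let $N^-\to\infty$. By (\ref{Phi}) and (\ref{land}), equations (1) become $f^\pm=0$. The others become $F_c=0$ and $F_{\rm stop}=0$, with $A^\pm(\vartheta,\varphi,T)$ in place of $A$. Each equation involves at most two passages, and there are finitely many kinds of equation. So the errors tend to zero uniformly in $n$ and in the $c_i$. Fix one $N^-$ for which they are smaller than the lower bounds of Steps 1 and 4.

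Deform the errors linearly to zero, and then deform $A^\pm$ linearly to $A_0^\pm$. No zero appears on the boundary of the domain. Indeed, at a boundary point either some group of variables $(\xi,\sigma)$ is on the boundary of its box, and Step 1 applies, or some $(\vartheta,\varphi,T)$ is on the boundary of $\mathcal O$, and Step 4 applies.

The deformed system is triangular. The equations $F=0$ determine all the $(\xi,\sigma)$, with degree $\pm1$. This fixes each $T$, and the equations $f^\pm=0$ then have nonzero degree in each $(\vartheta,\varphi)$. So the total degree is nonzero, and (1)--(4) have a solution.

Reversing and reflecting passages as the equations dictate, we obtain one solution of Newton's equations. It starts from rest and runs through $P_1$ from plus to minus. It makes an excursion of type $c_1$ and runs through $\tilde P_1$ from minus to plus. It makes an excursion of type $0$, and continues in this way until it ends at rest.

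\subsection{Reading the word.}
Increase $N^-$ if necessary, again independently of the $c_i$. By Step 4 and Proposition \ref{excursion}(iii), the solution is then collision-free, and its passages have the words $b^{\pm1}$. All its syzygies are transverse, since by (\ref{S}) a double zero of $S$ forces $S\equiv0$.

The two landing points joined by an excursion have the same sign of $S$ for type $0$, and opposite signs for the other types. So the word between them is $g_0=1$ for type $0$ and $g_k=\ell_k$ for type $k$. For a bounce type it is $\ell_k^i\ell_c\ell_k^j$ with $i+j$ even. The parity of $i$ is fixed by the direction in which arc $c$ is crossed. So this word is a fixed element $g_c\in\{\ell_c,\ \ell_k\ell_c\ell_k\}$. Likewise the first and last pieces of the solution have one fixed word $e\in\{1,\ell_3\}$. The whole word is
\begin{equation}\label{word}
(be)^{-1}\,g_{c_1}\cdots g_{c_n}\,(be).
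\end{equation}
The involutions $g_1,g_2,g_3$ generate $\W$. Hence every element of $\W$ has the form (\ref{word}).

\medskip

{\sc Proof of Theorems \ref{thmA} and \ref{thmB}.} Given $h\ne1$ in $\W$, we have found a collision-free solution from rest to rest with word $h$. It is a periodic brake orbit. If $h'$ is its word between two consecutive rests, then its word between any two rests is $1$ or $h'^{\pm1}$. So $h'=h$ for one of the two directions of travel. This proves Theorem \ref{thmB}. A periodic brake orbit accounts for at most two elements of the infinite group $\W$, and Theorem \ref{thmA} follows. QED

\medskip

{\sc Proof of Theorem \ref{thmC}.} Replace (4) by equation (3) for the plus ends of $\tilde P_n$ and $P_1$. The degree argument is unchanged. The word of one circuit is $b^{-1}g_{c_1}\cdots g_{c_n}b$, which is an arbitrary element of $\W$. If it has even length, then an even number of the $c_i$ are nonzero. The reflections then cancel, and the solution of (\ref{blow}) is periodic. Taking words identifies the fundamental group of the thrice punctured shape sphere, based in the northern hemisphere, with the subgroup of even words. So this solution or its mirror image lies in any prescribed class. QED

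\section{The bridge and its collisions.}\label{secBridge}

It remains to prove Proposition \ref{bridge}. We work in $\CC$.

\subsection{Generic masses.}

\begin{lemma}\label{three}
For all masses near $(1,1,1)$, the circle $W^u(L^*)$ meets all three basins. The circle $W^u(L)$ contains an escaping orbit, and it crosses $W^s(E_3)$ at a collision-free orbit.
\end{lemma}

{\sc Proof.} First take equal masses. The Appendix shows that an isosceles orbit of $W^u(L^*)$ escapes. Cyclic relabelling of the bodies fixes $L^*$ and permutes the basins, so all three are met.

Consider the two branches of $W^u(L)$ which are isosceles with apex $3$. They have $v>v_L$, so they cannot pass an equilateral shape. One therefore escapes, and the other converges to $E_3$ without collision. By Lemma \ref{walls} the second is an isolated intersection of the circle with the wall. Exchange bodies $1$ and $2$ and apply $\rho$. This fixes that orbit, reverses the circle, and exchanges the two sides of the wall. So the intersection is a crossing.

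These properties persist for nearby masses. Basins are open, and a short analytic arc whose ends lie on opposite sides of a wall contains a crossing. QED

\begin{lemma}\label{generic}
For almost all masses near $(1,1,1)$, condition (\ref{G1}) holds, every unstable axis of $L$ escapes, and no stable axis of $L$ lies in $W^u(L^*_\pm)$.
\end{lemma}

{\sc Proof.} On each of $W^u(L)$ and $W^s(L)$ the larger rate is less than twice the smaller. By Poincar\'e's theorem these surfaces have analytic linearizing coordinates which depend analytically on the masses, equal masses included. A smooth linearization of such a node is determined by its derivative. So the axes are the rays, in these coordinates, which lie over the eigenvectors of $\operatorname{Hess}U$.

The traceless part of $\operatorname{Hess}U/U$ at $L$ is an analytic function of the masses with values in a plane. Its norm is a constant times $\kappa$, and $\kappa^2$ has a nondegenerate minimum at $(1,1,1)$. So it is a local coordinate on the space of masses. The pairs (masses, unit eigenvector) therefore form a connected analytic annulus
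$$\{(te^{2i\phi},e^{i\phi}) : -t_0<t<t_0,\ \phi\in\R/2\pi\mathbb Z\}.$$
Each pair determines an unstable orbit and a stable orbit of $L$, analytically. On the circle $t=0$ we obtain all the unstable and stable orbits for equal masses.

The pairs whose unstable orbit does not escape form a closed analytic subset, by Lemma \ref{walls}. So do the pairs whose stable orbit lies in $W^u(L^*_\pm)=RW^s(L_\pm)$. By Lemma \ref{three} and its time reverse, neither subset contains the circle $t=0$. Both therefore have measure zero, and so do their projections to the space of masses. QED

\medskip

Fix such masses. Lemmas \ref{three} and \ref{generic} give part (b) of Proposition \ref{bridge}.

\subsection{Analytic arcs near Lagrange's restpoint.}
Consider the one-form
$$\alpha=2\,dv-\langle w,ds\rangle$$
on $\CC$. It extends over the binary collisions, because the regularization lifts the momentum canonically. Let $\mathcal X$ be the vector field (\ref{blow}). Then $\alpha(\mathcal X)=2v'-|w|^2=0$, and
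$$\mathcal L_{\mathcal X}\alpha=d\big(\tfrac12|w|^2-U\big)+\tfrac12v\langle w,ds\rangle=-\tfrac12v\,\alpha .$$
So near $L$, in the time of the linearization, the flow multiplies $\alpha$ by $e^{-t/2}$. Tangent vectors to $W^s(L)$ contract faster than this. Hence $\alpha$ vanishes on $W^s(L_\pm)$, and by time reversal on $W^u(L^*_\pm)$. This is the Lagrangian property of these manifolds; compare \cite{MMS}.

At a point $(0,y)$ we can therefore write $\alpha=C_1(y)\,du_1+C_2(y)\,du_2$. The smooth function $C_i$ has rate $-\mu_i-\frac12$ along the flow. The two stable rates are distinct, with ratio less than $2$, so Taylor expansion gives $C_i=k_iy_i$ for a constant $k_i$. Near $L$ the form $d\alpha$ is symplectic, and $\iota_{\mathcal X}d\alpha=-\frac12v\alpha$. So $\alpha$ is not zero at the points of an axis, and $k_i\neq0$. Thus
\begin{equation}\label{alpha}
\alpha=k_1y_1\,du_1+k_2y_2\,du_2+O(|u|),\qquad k_1k_2\ne0 .
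\end{equation}

\begin{lemma}\label{axis}
Let $x(t)$, $t\ge0$, be an analytic arc near $L$ with $x(0)\in W^s(L)$, not contained in $W^s(L)$.
\begin{itemize}
\item[(i)] As $t\to0$, the exit angles accumulate only at multiples of $\pi/2$.
\item[(ii)] If the arc lies in $W^u(L^*_\pm)$, the exit points tend to the $u_2$-axis.
\end{itemize}
\end{lemma}

{\sc Proof.} The functions $u_i(t)$ are smooth. Let $p_i\le\infty$ be their orders of vanishing at $0$. At least one is finite, since the arc and $W^s(L)$ are analytic. By (\ref{G1}), $p_1/\mu_1\ne p_2/\mu_2$. So $|u_1|^{1/\mu_1}/|u_2|^{1/\mu_2}$ tends to $0$ or to $\infty$. This ratio is constant along the flow, which proves (i).

In case (ii), $\alpha$ vanishes on the arc. By Lemma \ref{generic}, $y_1y_2\ne0$ at $x(0)$. The term of order $\min(p_1,p_2)-1$ in (\ref{alpha}) can then vanish only if $p_1=p_2$. As $\mu_1<\mu_2$, the ratio tends to $0$. QED

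\subsection{Existence of the bridge.}
We prove part (a). The circles $W^u(L^*)$ and $W^s(L_\pm)$ cut the level $\{v=0\}$ in compact connected analytic curves. The first differs from the other two, since it contains escaping orbits. So only finitely many orbits of $W^u(L^*)$ converge to $L_\pm$. If there are none, the circle lies in $\CC'$ and meets different basins, so it crosses a wall.

Otherwise these orbits cut the circle into open arcs lying in $\CC'$. Suppose that there is no crossing. If an arc meets a basin, then by Lemma \ref{walls} it lies in that basin, apart from a discrete set. Near an end of the arc, its orbits pass close to $L_+$ or $L_-$. By Lemma \ref{axis}(ii) they leave close to one of the two halves of the $u_2$-axis, or to its image under $\rho$. These orbits escape, by Lemma \ref{generic}, and $\rho$ preserves each basin. So the basin of the arc is the basin of one of the two halves of the $u_2$-axis. Then $W^u(L^*)$ meets at most two basins, contradicting Lemma \ref{three}. QED

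\subsection{Removing the collisions.}
We prove part (c). Let $Z\cong S^1\times(-v_L,\infty)$ be the cylinder of collision states over one binary point. We first show that no wall contains an open piece of $Z$.

On $Z$ we have $\alpha=2\,dv$. So $v$ is constant on any arc in the analytic set $Z\cap W^s(L_\pm)$. If there were such an arc, the set would contain a whole circle $v=\text{const}$. That circle contains collinear states, and collinear orbits cannot converge to $L_\pm$. Hence $Z\cap W^s(L_\pm)$ is discrete, and $Z\cap\CC'$ is connected. The wall $W^s(E_k)$ meets $Z\cap\CC'$ in a closed analytic subset which omits all large $v$. This subset therefore has dimension at most one.

Now take a small analytic section of the flow, transverse to $R\beta$ at the limit of the $x_n$. Slide the $x_n$ onto it. The orbit $\beta$ has finitely many binary collisions. For large $n$, a collision on the forward orbit of $Rx_n$ is close to one of them. Transport the germs of $Z\cap W^s(E_k)$ at these collisions back along $\beta$, and apply $R$. We see that the $x_n$ lie in an analytic germ of dimension at most one in the section. Such a germ is a finite union of analytically parameterized half-branches. The branches contained in $W^s(L)$ carry no $x_n$. Lemma \ref{axis}(i) applies to the others. This proves part (c), and completes the proofs of all three theorems. QED

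\section{Open questions.}

Q1. Do the theorems hold for exactly equal masses? There $\mu_1=\mu_2$, and Lemma \ref{axis} fails. It would be enough to exhibit one collision-free orbit at which $W^u(L^*)$ crosses a wall, since Section 5 would then need only a topological linearization at $L$. This looks well suited to validated numerics.

Q2. Does Theorem \ref{thmA} hold for all positive masses? Far from equal masses the symmetry behind Lemma \ref{three} is lost. When one mass is dominant, $S$ also ceases to oscillate at one of the three Euler restpoints.

\appendix
\section{An isosceles orbit which escapes.}

The fate of the following orbit is known from Sim\'o's study \cite{Simo} of the isosceles problem. We include a proof by hand.

Take unit masses. Let $\theta\in[-\frac\pi2,\frac\pi2]$ be arclength on the isosceles circle, with Euler's shape at $0$ and binary collision at $\pm\frac\pi2$. Then
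$$2U=\frac{\sqrt2}{\cos\theta}+\frac{4\sqrt2}{\sqrt{1+2\sin^2\theta}},\qquad dv=\tfrac12\sqrt{2U-v^2}\,|d\theta|\quad\text{on }\CC .$$
The minimum $2U=v_L^2=6$ is at $\theta=\pm\frac\pi4$. While $|v|<\sqrt6$, the angle $\theta$ reverses direction only at collisions. Write $\phi=\frac\pi2-|\theta|$. Follow the branch of $W^u(L^*)$ which leaves $\theta=\frac\pi4$ towards $\frac\pi2$.

{\sc It passes $-\pi/4$.} For $|\theta|\le\frac\pi3$ we have $2U\le v_E^2=5\sqrt2$. So there $\arcsin(v/v_E)$ grows by at most $\frac12|d\theta|$. It starts at $-\arcsin(v_L/v_E)<-67^\circ$. Hence $v<-2.29$ at $\theta=\frac\pi3$. For $\phi\le\frac\pi6$ we have $2U\le1.49/\phi+3.58\le3.37/\phi$. So the trip to collision and back adds at most $2\sqrt{3.37\pi/6}<2.66$ to $v$. On the return to $\frac\pi3$ we have $v<0.37$, so $\arcsin(v/v_E)<9^\circ$. Up to $\theta=-\frac\pi4$ this angle stays below $9^\circ+52.5^\circ<67^\circ$. The branch therefore passes $-\frac\pi4$ with $|v|<\sqrt6$.

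{\sc It does not come back.} Suppose that $v$ stays below $\sqrt6$ until the branch returns to $-\frac\pi4$, or that it converges there. Then it first has a second collision. Since $2U\ge\sqrt2/\phi+3.26$, each trip between an equilateral shape and the adjacent collision adds to $v$ at least
$$\frac12\int_0^{\sqrt2/2.74}\sqrt{\sqrt2/\phi-2.74}\;d\phi=\frac{\pi\sqrt2}{4\sqrt{2.74}}>0.67 .$$
So $v>-1.78$ at the first collision and $v<1.78$ at the second. Between them $\chi=\arcsin(v/\sqrt6)$ grows by less than $1.63$. On the other hand, with $\phi_1=\sqrt2/6$,
$$\frac{d\chi}{|d\theta|}=\frac12\sqrt{\frac{2U-v^2}{6-v^2}}\ge\frac12\sqrt{\frac{2U}6}\ge\frac12\max\Big(1,\sqrt{\phi_1/\phi}\Big).$$
So $\chi$ grows by at least $\frac\pi2+\phi_1>1.8$, a contradiction.

Thus $v$ exceeds $\sqrt6$ while $\theta<-\frac\pi4$. From then on $\theta$ cannot reach $-\frac\pi4$. No restpoint is left for the branch to converge to, so it escapes. QED

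\end{document}
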